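\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\T{\mathbb T}
\def\OO{\mathcal O}
\def\ok{\OO_{\!K}}
\def\uk{\ok^*}
\def\ol{\OO_{\!L}}
\def\ul{\ol^*}
\def\TT{\mathfrak T}
\def\inv{^{-1}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\Ht}{Ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Rigidity of C*-algebras from number fields]{Superrigidity of C*-algebras arising from number fields and the reconstruction of the field}
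\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cuntz, Deninger and Laca attached a C*-dynamical system to every number field $K$. Its low-temperature equilibrium states come from traces on the C*-algebras of the groups $J\rtimes\uk$, where $J$ is an integral ideal. We prove that this system determines $K$ up to isomorphism whenever $K$ is not a CM field, and that it determines the maximal real subfield otherwise. The source of this is a rigidity theorem for the group C*-algebras. If $K$ is not CM and has unit rank at least $2$, then every discrete group whose reduced C*-algebra is isomorphic to $C^*(J\rtimes\uk)$ is a group of affine transformations of $K$, with linear part $\uk$ and a lattice of translations. There are finitely many such groups, and only one has this C*-algebra when $\ok$ is a principal ideal domain generated by its units. We thus obtain C*-superrigid polycyclic groups with infinite conjugacy classes. The same method shows that $\Z[1/pq]\rtimes\Z^2$, the group of Furstenberg's $\times p\ \times q$ problem, is C*-superrigid.
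\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field with ring of integers $\ok$ and group of units $\uk$, and put $\ok^\times=\ok\setminus\{0\}$. The affine monoid $\ok\rtimes\ok^\times$ acts on its own $\ell^2$-space by the isometries $L_{(b,a)}\xi_{(y,z)}=\xi_{(b+ay,az)}$. These generate the C*-algebra $\TT[\ok]$ of Cuntz, Deninger and Laca \cite{CDL}, which carries the time evolution
\[
\sigma_t(L_{(b,a)})=|N_{K/\Q}(a)|^{it}L_{(b,a)},\qquad t\in\R .
\]
At inverse temperatures greater than $2$, the KMS states are parametrized by traces on the algebras $C^*(J\rtimes\uk)$, with one ideal $J$ from each ideal class. Laca and Warren \cite{LW} studied these algebras through the action of $\uk$ on the torus $\hat J$. They showed that classifying the traces is a form of Furstenberg's conjecture. They also deduced from Berend's theorem \cite{B} that every proper closed invariant subset of $\hat J$ is finite exactly when $K$ has unit rank at least $2$ and is not a CM field, that is, not a totally imaginary quadratic extension of a totally real field $K^+$. For these fields they computed the primitive ideal space.

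Here we ask how much of the arithmetic these algebras retain. Li \cite{Li} proved that $\TT[\ok]$ determines the Dedekind zeta function among fields with a given number of roots of unity. Further invariants of class field theoretic nature were extracted from K-theory by Bruce and Li \cite{BL1}, and from partition functions by Bruce, Laca and Takeishi \cite{BLT}. Bruce and Li recover the field itself when the canonical Cartan subalgebra is part of the data \cite{BL2}. For the Bost--Connes system of $K$, a different construction, the field was recovered by Kubota and Takeishi \cite{KT}. We prove that \emph{the system $(\TT[\ok],\sigma)$ determines $K$ among all number fields whenever $K$ is not CM}, and that it determines $K^+$ when $K$ is CM, Theorem \ref{field}.

The corresponding question for groups has its own history. A group $\Gamma$ is \emph{C*-superrigid} if every discrete group $G$ with $C^*_r(G)\cong C^*_r(\Gamma)$ is isomorphic to $\Gamma$. Torsion-free abelian groups have this property \cite{Sch}, as do finitely generated torsion-free $2$-step nilpotent groups \cite{ER} and free nilpotent groups \cite{Om}, but not all torsion-free groups do \cite{CHS}. The amenable examples listed in \cite{ACF} are virtually nilpotent, and the existence of an amenable example with infinite conjugacy classes (icc) is recorded there as unknown. Our main result, Theorem \ref{main}, concerns the fields singled out in \cite{LW} and makes no assumption on $G$. It says that \emph{if $C^*_r(G)\cong C^*(J\rtimes\uk)$, then $G$ is a group of affine transformations of $K$ with linear part $\uk$ and a lattice of translations.} Only finitely many groups are of this kind, and $\ok\rtimes\uk$ is C*-superrigid if $\ok$ is a principal ideal domain generated by its units. The theorem also covers torsion-free groups of $S$-units with Berend's property. In particular, the group $\Z[1/pq]\rtimes\Z^2$, whose C*-algebra was studied by Bruce and Scarparo \cite{BS}, is C*-superrigid, Corollary \ref{examples}.

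The paper has the following plan. In Section \ref{ground} we extract $C^*(\ok\rtimes\uk)$ from the time evolution. In Section \ref{winding} we look at the finite-dimensional irreducible representations, which form tori indexed by finite orbits. We show that the determinant of any unitary winds at the same rate around almost all of these tori. This lets us read the isotropy groups, as sublattices of one lattice, from the C*-algebra. The use of homotopy classes of unitaries to recover abelian quotients goes back to \cite{Sch} and \cite{ER}.

In Section \ref{berend} we transfer this information to an unknown group $G$. It forces $G$ to have a large abelian normal subgroup, whose dual inherits Berend's property. An argument of the kind familiar for just-infinite modules, cf.\ \cite{RW}, then produces a number field. In Section \ref{periodic} we identify that field with $K$ by counting periodic points. The idea of recovering eigenvalues from such counts is due, for a single automorphism, to Fried \cite{Fr}. Our counts are averaged over the roots of unity, and this is where most of the work lies. The rigidity theorems are assembled in Section \ref{rigidity}.

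We use only the topological theorems of Furstenberg and Berend. The generalized Furstenberg conjecture is neither needed nor settled here, and the reconstruction of CM fields of degree at least $8$ remains open.

\section{From the time evolution to the affine group}\label{ground}

The following fact is implicit in the description of ground states in \cite{CDL}. We give a direct proof.

\begin{proposition}\label{corner}
Let $K$ and $L$ be number fields. If some isomorphism $\TT[\ok]\to\TT[\ol]$ intertwines the time evolutions, then $C^*(\ok\rtimes\uk)\cong C^*(\ol\rtimes\ul)$.
\end{proposition}

\begin{proof}
Put $\Gamma=\ok\rtimes\uk$. Let $C\subset\ok$ be a coset of a nonzero ideal $I$, and let $g=(b,a)\in K\rtimes K^*$ satisfy $b+aC\subset\ok$. Define $v_{g,C}\,\xi_{(y,z)}=\xi_{(b+ay,az)}$ if $y\in C$ and $z\in I$, and $v_{g,C}\,\xi_{(y,z)}=0$ otherwise. Write $e_C$ for the projection $v_{(0,1),C}$. The $v_{g,C}$ are the nonzero products of the generators and their adjoints, cf.\ \cite{CDL}, so they span a dense subspace of $\TT[\ok]$. Averaging over $\R$ shows that the eigenspace
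\[
\TT_\lambda=\{v\in\TT[\ok]:\sigma_t(v)=\lambda^{it}v\text{ for all }t\}
\]
is the closed span of the $v_{g,C}$ with $|N_{K/\Q}(a)|=\lambda$. The closed span of the sets $\TT_\lambda\TT_\lambda^*$ with $\lambda>1$ is an ideal of $\TT_1$. The quotient $B$ depends only on the C*-dynamical system.

If $I$ does not have minimal norm among the integral ideals of its class, then $e_C$ is the range projection of an element of $\TT_\lambda$ with $\lambda>1$. Hence only finitely many $e_C$ are nonzero in $B$. Let $f\in B$ be the supremum of those with $I\neq\ok$. Consider $v=v_{g,C}\in\TT_1$. If $I\ne\ok$, then also $aI\neq\ok$, so $v=fvf$ in $B$. If $I=\ok$, then $v=L_g$ with $g\in\Gamma$, and $v$ permutes the projections that define $f$. Thus $f$ is central and $(1-f)B$ is a quotient of $C^*(\Gamma)$. The action of $\TT_1$ on the invariant subspace $\ell^2(\Gamma)$ factors through $(1-f)B$ and restricts to the regular representation of the amenable group $\Gamma$. Therefore $(1-f)B\cong C^*(\Gamma)$.

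For $I\ne\ok$, the projection $e_C$ is unitarily equivalent in $\TT_1$ to a projection orthogonal to it. So every character of $B$ vanishes on $f$. Elements of $\Gamma$ outside $\ok$ have infinite conjugacy classes, so the centre of $C^*(\Gamma)$ lies in $C^*(\ok)$ and contains no nontrivial projection. It follows that $1-f$ is the only minimal central projection of $B$ on which some character is nonzero.
\end{proof}

\section{Finite orbits and winding numbers}\label{winding}

We work in a setting that includes both groups of units and Furstenberg's example.

\begin{definition}
An \emph{affine pair} $(J,U)$ in a number field $K$ consists of an infinite finitely generated subgroup $U\subset K^*$ and a finitely generated $\Z[U]$-submodule $J\subset K$ that spans $K$ over $\Q$. Here $\Z[U]$ is the subring of $K$ generated by $U$. We call $(J,U)$ a \emph{Berend pair} if every proper closed $U$-invariant subset of $\hat J$ is finite.
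\end{definition}

By \cite[Theorem 4.3]{LW}, a nonzero ideal $J\subset\ok$ gives a Berend pair $(J,\uk)$ if and only if $K$ is not CM and has unit rank at least $2$.

For an affine pair, let $W$ be the torsion subgroup of $U$, let $w=|W|$, and let $\bar U=U/W\cong\Z^r$. The isotropy group of $x\in\hat J$ is $U_x$, and its image in $\bar U$ is $\bar U_x$. A finite orbit $Ux$ is \emph{regular} if $U_x\cap W=\{1\}$, in which case
\begin{equation}\label{orbitsize}
|Ux|=w\,[\bar U:\bar U_x].
\end{equation}
We normalize the absolute values $\|\cdot\|_v$ of $K$ so that the product formula holds. Let $S$ consist of the archimedean places and the finite places at which $U$ is unbounded.

\begin{lemma}\label{basic}
Let $(J,U)$ be an affine pair.
\begin{enumerate}
\item For $u\in U\setminus\{1\}$, the group $\Fix(u)$ of fixed points in $\hat J$ has order $\prod_{v\in S}\|u-1\|_v$. The points with finite orbit are the torsion points, and all but finitely many finite orbits are regular.
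\item For all but finitely many primes $\ell$ there is a point $x$ of order $\ell$ such that $U/U_x$ is cyclic.
\item The isotropy groups of the torsion points outside any given finite set generate $U$.
\item If $(J,U)$ is a Berend pair, then every finite index subgroup of $U$ generates the field $K$, and no embedding $K\to\C$ maps $U$ into the unit circle.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring of $S$-integers $\OO_S=\ok[U]$ is a finitely generated $\Z[U]$-module, so each of $J$ and $\OO_S$ contains a nonzero integer multiple of the other. They have finite rank, hence they are commensurable. Now $\Fix(u)$ is dual to $J/(u-1)J$, and $[J:(u-1)J]=[\OO_S:(u-1)\OO_S]$ is the stated product. A point with finite orbit lies in one of the finite groups $\Fix(u)$. Conversely, the points killed by a given positive integer form a finite invariant set. The orbits that are not regular lie in $\bigcup_{\zeta\in W\setminus\{1\}}\Fix(\zeta)$.

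(2) If no place of $S$ lies over $\ell$, then $J/\ell J$ is a nonzero finite module. It has a quotient isomorphic to a residue field $F$ of $\Z[U]$. A nontrivial character $x$ of $F$ has order $\ell$, and $U/U_x$ embeds in $F^*$.

(3) Let $m$ kill the torsion points of the given set. If $\Fix(u)$ lies in that set, then $mJ\subset(u-1)J$, so $m/(u-1)$ is integral over $\Z[U]$. Thus $u$ and $1-u$ are units of $\OO_S[1/m]$. By the Siegel--Mahler theorem on the unit equation \cite{EG}, there are only finitely many such $u$. The remaining elements generate $U$.

(4) Suppose that a finite index subgroup generates a proper subfield $F$. The annihilator of $J\cap F$ is an infinite proper closed subgroup of the connected group $\hat J$, so it is nowhere dense. It has finitely many images under $U$, and their union contradicts Berend's property. Suppose next that an embedding $\alpha$ has modulus $1$ on $U$. For small $\varepsilon>0$, the characters $j\mapsto\exp(i\operatorname{Re}(z\alpha(j)))$ with $|z|\le\varepsilon$ form an infinite proper closed invariant set, again a contradiction.
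\end{proof}

For a C*-algebra $A$, let $\Irr_n(A)$ be the set of classes of irreducible representations of dimension $n$. We give it the Hausdorff topology of pointwise convergence of the functions $\Tr\pi(\cdot)$. A \emph{component} of $A$ is a connected component of one of these spaces.

Suppose now that $A=C^*(G)$, and that $\delta:G\to\Lambda$ is a surjection onto a free abelian group of finite rank. A character $\theta\in\hat\Lambda$ \emph{twists} a representation $\pi$ into $(\theta\pi)(g)=\theta(\delta(g))\pi(g)$. If $\pi\in\Irr_n(A)$ and $\theta\pi\cong\pi$, then taking determinants gives $\theta^n=1$. So the stabilizer of $\pi$ is the annihilator of a finite index subgroup $\Lambda_\pi\subset\Lambda$, and the orbit $\hat\Lambda\pi$ is homeomorphic to the dual torus of $\Lambda_\pi$. This identifies $\Lambda_\pi$ with the group of homotopy classes of maps $\hat\Lambda\pi\to\T$.

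Every finite-dimensional representation $\pi$ defines homomorphisms
\[
\rk_\pi:K_0(A)\to\Z\qquad\text{and}\qquad\wind_\pi:K_1(A)\to\Lambda .
\]
The first takes a projection to the rank of its image. The second takes a unitary matrix $v$ over $A$ to the character of $\hat\Lambda$ that is homotopic to $\theta\mapsto\det(\theta\pi)(v)$. Both are additive in $\pi$ and unchanged by twisting. For a group element $g$ we have
\begin{equation}\label{windg}
\wind_\pi[g]=(\dim\pi)\,\delta(g).
\end{equation}
For the group $J\rtimes U$ we always take $\delta$ to be the projection onto $\bar U$.

\begin{lemma}\label{components}
Let $(J,U)$ be an affine pair. The components of $C^*(J\rtimes U)$ are the orbits of the twisting action, so they are $r$-tori. Each lies over a finite orbit $Ux\subset\hat J$, and its members have dimension $|Ux|$ and satisfy $\Lambda_\pi=\bar U_x$. Finitely many components lie over each finite orbit, and exactly one lies over each regular orbit.
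\end{lemma}

\begin{proof}
The restriction to $J$ of a finite-dimensional irreducible representation is supported on a finite orbit. By Mackey's theory, the irreducible representations over the finite orbit $Ux$ are the pairwise inequivalent representations
\[
\pi_{x,\kappa}=\Ind_{J\rtimes U_x}^{J\rtimes U}(x\otimes\kappa),\qquad\kappa\in\hat U_x .
\]
Twisting multiplies $\kappa$ by the restriction of $\theta$. So the stabilizer is the annihilator of $\bar U_x$, and there are $|U_x\cap W|$ twisting orbits over $Ux$. Fix $u\in U$ of infinite order. All orbits of size $n$ lie in the finite set $\Fix(u^n)$. Hence $\Irr_n$ is a finite union of compact connected twisting orbits, which must be its components.
\end{proof}

The next proposition extends the proportionality in \eqref{windg} from group elements to all unitaries. This is what makes it usable after an arbitrary isomorphism.

\begin{proposition}\label{uniform}
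Let $(J,U)$ be an affine pair and $A=C^*(J\rtimes U)$. There are homomorphisms $\Delta_0:K_0(A)\to\frac1w\Z$ and $\Delta_1:K_1(A)\to\bar U\otimes\Q$ such that
\[
\rk_\pi=(\dim\pi)\,\Delta_0\qquad\text{and}\qquad\wind_\pi=(\dim\pi)\,\Delta_1
\]
for every irreducible representation $\pi$ over a regular orbit.
\end{proposition}

\begin{proof}
We treat $\wind$; the argument for $\rk$ is the same. Assume first that $U$ is torsion-free, and write $1$ for the trivial representation. Let $\pi=\pi_{x,\kappa}$ have dimension $n$, let $m$ be the order of $x$, and let $\varphi$ be the endomorphism of $A$ induced by $(j,u)\mapsto(mj,u)$. On $K_*(C^*(J))=\bigwedge^*J$ it acts as $m^k$ in degree $k$. Applying the Pimsner--Voiculescu sequence \cite{PV} and the five lemma $r$ times, we see that $\varphi_*$ is an automorphism of $K_*(A)\otimes\Q$.

The representation $\pi\circ\varphi$ is trivial on $J$, so it is a sum of $n$ twists of $1$. Composition with $\varphi$ commutes with twisting, and $1\circ\varphi=1$. Hence
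\[
\wind_\pi\circ\,\varphi_*=n\wind_1=n\wind_1\circ\,\varphi_* .
\]
Since $\bar U$ is torsion-free, $\wind_\pi=n\wind_1$.

In general write $U=W\times U_0$ and $A_0=C^*(J\rtimes U_0)$. Induction from $J\rtimes U_0$ commutes with twisting, and it is given by composition with a fixed homomorphism $\iota:A\to M_w(A_0)$. Let $Ux$ be regular, and let $\pi_0$ be an irreducible representation of $A_0$ over $U_0x$. By the first part,
\[
\frac{\wind_{\Ind\pi_0}}{\dim\Ind\pi_0}=\frac1w\wind_1\circ\,\iota_*=:\Delta_1 .
\]
By Lemma \ref{components}, all irreducible summands of $\Ind\pi_0$ belong to the single component over $Ux$. The result follows.
\end{proof}

\section{Berend's property and groups with the same C*-algebra}\label{berend}

\begin{definition}
Two affine pairs $(J,U)$ and $(M,Q)$ have \emph{matching orbits} if there is an identification $\bar U\otimes\Q=\bar Q\otimes\Q$ with the following property. After finitely many finite orbits are discarded on each side, including all that are not regular, there is a bijection $Ux\leftrightarrow Qy$ between the remaining finite orbits such that
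\[
|Ux|=|Qy|\qquad\text{and}\qquad\bar U_x=\bar Q_y .
\]
The matching is \emph{complete} if no orbit is discarded. We write $W'$ for the torsion subgroup of $Q$ and $w'$ for its order.
\end{definition}

\begin{theorem}\label{structure}
Let $(J,U)$ be a Berend pair, and let $G$ be a discrete group with $C^*_r(G)\cong C^*(J\rtimes U)$. Then there is a Berend pair $(M,Q)$ in a number field $K'$ such that
\begin{enumerate}
\item $G$ is isomorphic to a subgroup of $K'\rtimes Q$ that maps onto $Q$ with kernel $M$;
\item $(J,U)$ and $(M,Q)$ have matching orbits, and the matching is complete if $U$ is torsion-free.
\end{enumerate}
\end{theorem}

We need four lemmas. Throughout the section we identify $C^*_r(G)$ with $A=C^*(J\rtimes U)$. Since $A$ is separable and has a character, $G$ is countable and amenable. Let $\Lambda$ be the quotient of $G/[G,G]$ by its torsion subgroup, let $\delta:G\to\Lambda$ be the quotient map, and put $G_0=\ker\delta$. From now on $\Lambda_\pi$ refers to $G$ and $\delta$. The first lemma holds for every affine pair.

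\begin{lemma}\label{lattices}
The group $\Lambda$ is free abelian of rank $r$, and the components of $A$ are the orbits of $\hat\Lambda$. One can identify $\Lambda$ with a subgroup of $\bar U\otimes\Q$ containing $\bar U$ in such a way that $\Lambda_\pi=\bar U_x$ whenever $\pi$ lies over a regular orbit $Ux$.
\end{lemma}

\begin{proof}
The connected group $\hat\Lambda$ is a component of $\Irr_1(A)$, so it is homeomorphic to an $r$-torus. Its first \v Cech cohomology group is $\Lambda$, whence $\Lambda\cong\Z^r$. For $\pi$ in a component $Z$, the orbit $\hat\Lambda\pi$ is an $r$-torus embedded in the $r$-torus $Z$. By invariance of domain it is all of $Z$.

The homomorphism $g\mapsto\Delta_1[g]$ from $G$ to $\bar U\otimes\Q$ has the form $\phi\circ\delta$. Let $Z\subset\Irr_n(A)$ lie over a regular orbit $Ux$, and let $\pi\in Z$. The two twisting actions identify the group of homotopy classes of maps $Z\to\T$ with $\Lambda_\pi$ and with $\bar U_x$. We obtain an isomorphism $\Lambda_\pi\to\bar U_x$. For $g\in G$, the class of the map $\rho\mapsto\det\rho(g)$ on $Z$ is $n\delta(g)$ in the first description, by \eqref{windg}. It is $n\phi(\delta(g))$ in the second, by Proposition \ref{uniform}. So the isomorphism agrees with $\phi$ on $n\Lambda$, and hence on $\Lambda_\pi$. It follows that $\phi$ is injective and that $\phi(\Lambda_\pi)=\bar U_x$. By Lemma \ref{basic}(3), these groups $\bar U_x$ generate $\bar U$, so $\bar U\subset\phi(\Lambda)$.
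\end{proof}

For the rest of the section, $(J,U)$ is a Berend pair. The next lemma contains what we need about the primitive ideal space, cf.\ \cite[Section 5]{LW} and \cite{BS}.

\begin{lemma}\label{ideals}
The irreducible representations of a proper quotient of $A$ are finite-dimensional and lie in finitely many components. Consequently, a family of representations that meets infinitely many components is jointly faithful, and $G$ is icc.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(1), the amenable group $U$ acts topologically freely on $\hat J$. So every nonzero ideal of $A=C(\hat J)\rtimes U$ meets $C(\hat J)$ nontrivially \cite{AS}. The intersection is $C_0(\hat J\setminus F)$ for a proper closed invariant set $F$, which is finite. The irreducible representations that kill the ideal are therefore among the $\pi_{x,\kappa}$ with $x\in F$. This proves the first two assertions.

There are infinitely many components. Given two nonzero ideals, some irreducible representation therefore kills neither. So $A$ is prime and its centre is trivial. The sum of the elements of a finite conjugacy class is central, hence $G$ is icc.
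\end{proof}

\begin{lemma}\label{abelian}
The group $G_0$ has a nontrivial torsion-free abelian subgroup $M_0$ of finite index that is normal in $G$. If $M_1\subset G_0$ is any abelian normal subgroup of $G$, then every proper closed $G$-invariant subset of $\hat M_1$ is finite.
\end{lemma}

\begin{proof}
Let $\pi\in\Irr_n(A)$ lie over a regular orbit $Ux$ such that $U/U_x$ is cyclic. By Lemma \ref{lattices} and \eqref{orbitsize}, the group $\Lambda/\Lambda_\pi$ contains the cyclic group $\bar U/\bar U_x$ of order $n/w$. So its dual, the stabilizer of $\pi$, contains a character $\theta$ of order $n/w$. Choose a unitary $Y$ with
\[
Y\pi(g)Y^*=\theta(\delta(g))\,\pi(g),\qquad g\in G .
\]
Then $\pi(g)$ carries the $z$-eigenspace of $Y$ to the $\theta(\delta(g))z$-eigenspace. By irreducibility, $G$ permutes the eigenspaces transitively. Hence there are $n/w$ of them, each has dimension $w$, and each is invariant under $G_0$.

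By Lemmas \ref{basic}(2) and \ref{ideals}, these representations $\pi$ are jointly faithful. So the subalgebra $C^*(G_0)\subset A$ has a faithful family of $w$-dimensional representations, and it is of type I. By Thoma's theorem \cite{Th}, a countable group of type I is virtually abelian. Thus $G_0$ has an abelian subgroup $B$ of finite index.

Let $B'$ be the group of elements of $G_0$ with finitely many $G_0$-conjugates. It is generated by $B$ and finitely many further elements, each with a centralizer of finite index. So its centre $M_0$ has finite index in $G_0$. Being characteristic in $G_0$, it is normal in $G$. Since $A$ is not commutative, $G_0$ is nontrivial. Since $G$ is icc, $G_0$ and $M_0$ are then infinite.

The representations over regular orbits are jointly faithful. So Proposition \ref{uniform} gives $\Delta_0[p]\ge1/w$ for every nonzero projection $p\in A$, while $\Delta_0[1]=1$. Hence $A$ has no infinite strictly decreasing sequence of projections. Averaging over subgroups, we see that $G$ has no infinite strictly increasing sequence of finite subgroups. The torsion subgroup of $M_0$ is therefore finite. It is normal in the icc group $G$, so it is trivial.

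Finally, let $F\subset\hat M_1$ be nonempty, proper, closed and invariant. The restriction of $\bigoplus_{y\in F}\Ind_{M_1}^Gy$ to $C^*(M_1)=C(\hat M_1)$ has kernel $C_0(\hat M_1\setminus F)\neq0$. So $C(F)$ embeds in a proper quotient of $A$. Twisting by $\hat\Lambda$ does not change the restriction of a representation to $M_1$. By Lemmas \ref{lattices} and \ref{ideals}, $C(F)$ thus has a faithful finite-dimensional representation, and $F$ is finite.
\end{proof}

\begin{lemma}\label{embedding}
There are a Berend pair $(M,Q)$ in a number field $K'$ and an integer $m\geq1$ such that $G$ is isomorphic to a subgroup of $\frac1mM\rtimes Q$ that maps onto $Q$ with kernel $M$. Moreover, $\Lambda=\bar Q$ and $G_0/M=W'$.
\end{lemma}

\begin{proof}
The group $Q_0=G/M_0$ is finitely generated and has finite commutator subgroup. So it has a central subgroup $C\cong\Z^r$ of finite index. By Lemma \ref{abelian}, every nonzero $Q_0$-submodule of $M_0$ has finite annihilator, and hence finite index. Therefore $M_0$ is finitely generated as a $Q_0$-module, and thus as a $C$-module, and $V=M_0\otimes\Q$ is a simple $\Q Q_0$-module.

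Let $K'$ be the image of the group algebra $\Q C$ in $\operatorname{End}(V)$. A nonzero $c\in K'$ satisfies $cV=V$ by simplicity. Since $V$ is a faithful finitely generated $K'$-module, $c$ is invertible by Nakayama's lemma. So $K'$ is a field. It is a finitely generated $\Q$-algebra, hence a number field.

Suppose that $V_1\subset V$ is a proper nonzero $K'$-subspace. The annihilator of $V_1\cap M_0$ is an infinite nowhere dense closed subgroup of $\hat M_0$, and it has finitely many images under $Q_0$. Their union contradicts Lemma \ref{abelian}. So we may identify $V$ with $K'$, and $Q_0$ acts through a homomorphism to $K'^*$. Let $Q$ be its image and $D$ its kernel.

Since $G$ is icc, some $c\in C$ acts on $V$ as a scalar different from $1$. A central element acts trivially on cohomology, so $H^2(Q_0,V)=0$. Hence the inclusion $M_0\subset V$ extends to an embedding $G\subset V\rtimes Q_0$ over $Q_0$. As $Q_0$ is finitely generated, $G$ lies in $\frac1mM_0\rtimes Q_0$ for some $m$, and it has finite index there. The normal subgroup $\{0\}\times D$ commutes with $V\rtimes C$, so its elements have finite conjugacy classes. It therefore meets $G$ trivially, and so it is finite.

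Thus $G$ embeds in $\frac1mM_0\rtimes Q$, and $Q$ has rank $r$. The kernel $M$ of $G\to Q$ lies between $M_0$ and $\frac1mM_0$, so $(M,Q)$ is an affine pair. The surjection $\Lambda\to\bar Q$ is an isomorphism because the ranks agree. In particular $M\subset G_0$ and $G_0/M=W'$. By Lemma \ref{abelian}, $(M,Q)$ is a Berend pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Part (1) is in Lemma \ref{embedding}. The extension need not split, so for (2) we must exclude multiplicities. Let $\pi\in\Irr_n(A)$. Its restriction to $M$ is the sum of the characters in a finite orbit $Qy$, each with the same multiplicity $e$, and $n=e|Qy|$. Both $Qy$ and $e$ depend only on the component of $\pi$. Call the component \emph{good} if $Qy$ and the orbit $Ux\subset\hat J$ under $\pi$ are both regular. By Lemmas \ref{basic}(1) and \ref{ideals}, all but finitely many components are good.

Let $\pi$ belong to a good component. Its restriction to $G_0$ is a sum of $|Qy|/w'$ inequivalent irreducible representations induced from $M$, each with multiplicity $e$. So the commutant of $\pi(G_0)$ has dimension $e^2|Qy|/w'=en/w'$. On the other hand, $\Lambda$ acts on this commutant by conjugation, and the weight spaces consist of intertwiners between $\pi$ and its twists. By Schur's lemma the dimension is $[\Lambda:\Lambda_\pi]$. Lemma \ref{lattices} and \eqref{orbitsize} show that this index is $[\Lambda:\bar U]\,n/w$. Hence
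\begin{equation}\label{mult}
e=[\Lambda:\bar U]\,w'/w
\end{equation}
is the same for all good components.

Suppose that $y$ has prime order $\ell\nmid m$. It has a unique extension to a character of $\frac1mM$ of order $\ell$, and this extension is fixed by $Q_y$. So $y$ extends to a character of its stabilizer $G_y\subset\frac1mM\rtimes Q_y$, and the induced representation is irreducible with $e=1$. By Lemma \ref{basic}(2) there are infinitely many such orbits. Therefore $e=1$ on every good component.

A representation $\pi$ in a good component is thus induced from a character of $G_y$ that extends $y$. By Mackey's theory, the other irreducible representations over $Qy$ arise on multiplying this character by characters of $Q_y$. Since $Q_y$ embeds in $\Lambda$, they form one component, and $\Lambda_\pi=\bar Q_y$. We conclude that
\[
|Ux|=n=|Qy|\qquad\text{and}\qquad\bar U_x=\Lambda_\pi=\bar Q_y .
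\]
Every finite orbit in $\hat M$ supports an irreducible representation of $G$, which is finite-dimensional by Lemma \ref{ideals}. So the good components account for all but finitely many finite orbits on each side, and they give the matching. If $w=1$, then \eqref{mult} gives $w'=1$, every component is good, and the matching is complete.
\end{proof}

\section{Periodic points and number fields}\label{periodic}

This section uses no operator algebras.

\begin{theorem}\label{arithmetic}
Let $(J,U)$ and $(M,Q)$ be Berend pairs in $K$ and $K'$ with matching orbits. Suppose either that $U=\uk$, or that $U$ is torsion-free and the matching is complete. Then there is a field isomorphism $K'\to K$ that carries $Q$ onto $U$.
\end{theorem}

We first turn the matching into a numerical identity. For an affine pair and $h\in\bar U\setminus\{1\}$, put
\[
\Theta(h)=\sum_{u\in U,\ uW=h}|\Fix(u)|,
\]
and let $\Theta'$ be the corresponding function for $(M,Q)$.

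\begin{lemma}\label{counts}
If two affine pairs have matching orbits, then $\bar U=\bar Q$ and $w=w'$. The difference $\Theta-\Theta'$ is constant on the nontrivial elements of a finite index subgroup, and it vanishes identically if the matching is complete.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(3), the groups $\bar U_x=\bar Q_y$ of matched orbits generate both $\bar U$ and $\bar Q$. Then \eqref{orbitsize} gives $w=w'$. A regular orbit $Ux$ contributes $|Ux|$ to $\Theta(h)$ if $h\in\bar U_x$, and nothing otherwise. So matched orbits contribute equally. Each of the finitely many discarded orbits makes a constant contribution on the image of its isotropy group.
\end{proof}

Write $H=\bar U=\bar Q$, and choose homomorphic sections $h\mapsto u_h\in U$ and $h\mapsto q_h\in Q$. Through them we regard the embeddings $\alpha:K\to\C$ and $\beta:K'\to\C$ as characters $H\to\C^*$. Assume that none of these has constant modulus. This holds for Berend pairs by Lemma \ref{basic}(4), and for full groups of units by Dirichlet's theorem.

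A \emph{chamber} is a nonempty subset of $H$ obtained by prescribing a strict sign for each of the nonzero functionals $\log\|u_h\|_v$ and $\log\|q_h\|_{v'}$. The intersection of a chamber with a finite index subgroup is a semigroup that generates that subgroup. Distinct characters of the subgroup are therefore linearly independent on this intersection.

Let $\Ht(u)=\prod_v\max(1,\|u\|_v)$, the product being over all places. For $u\in U$ with image in a given chamber, Lemma \ref{basic}(1) reads
\begin{equation}\label{product}
|\Fix(u)|=\Ht(u)\prod_\alpha|1-\tilde\alpha(u)|,
\end{equation}
where $\tilde\alpha$ is whichever of $\alpha$ and $1/\alpha$ has modulus less than $1$ on the chamber. Hence $\Theta(h^k)\sim w\Ht(u_h)^k$ as $k\to\infty$, and Lemma \ref{counts} gives
\begin{equation}\label{heights}
\Ht(u_h)=\Ht(q_h)\qquad\text{for $h$ in any chamber.}
\end{equation}
If $U$ and $Q$ consist of algebraic units, then by the product formula and continuity this becomes
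\begin{equation}\label{walls}
\sum_\alpha\bigl|\log|\alpha|\bigr|=\sum_\beta\bigl|\log|\beta|\bigr|\qquad\text{on }H\otimes\R .
\end{equation}

\begin{lemma}\label{mobius}
Suppose that $|\Fix(u_h)|=|\Fix(q_h)|$ for all $h\neq1$ in a finite index subgroup $H_1\subset H$. Then $\alpha=\beta^{\pm1}$ on $H_1$ for some embeddings $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}
Let $h\in H_1$ lie in a fixed chamber. By \eqref{product} and \eqref{heights},
\[
\sum_\alpha\log|1-\tilde\alpha(h)^k|=\sum_\beta\log|1-\tilde\beta(h)^k|\qquad\text{for all }k\ge1 .
\]
With $\mu$ the M\"obius function, $\sum_{k\ge1}\mu(k)k\inv\log|1-z^k|=-\operatorname{Re}z$ for $|z|<1$. Both families are stable under complex conjugation, so $\sum_\alpha\tilde\alpha(h)=\sum_\beta\tilde\beta(h)$. The result follows from the linear independence of characters.
\end{proof}

When $U$ has torsion we know only the sum $\Theta$, and not its individual terms. The next lemma overcomes this for full groups of units.

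\begin{lemma}\label{units}
In the situation of Theorem \ref{arithmetic}, suppose that $U=\uk$. Then $Q$ consists of algebraic units, and $\alpha=\beta^{\pm1}$ on a finite index subgroup of $H$ for some embeddings $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}
Here $w=w'$ is even, $S$ is the set of archimedean places of $K$, and $|S|\ge3$. Choose an embedding $\alpha_v$ for each $v\in S$ and put $\ell_v=\log|\alpha_v|$. By Dirichlet's theorem, the only linear relation among the $\ell_v$ is the product formula, which involves all of them.

Choose a finite index subgroup $H_1$ on which $\Theta-\Theta'$ is constant, and on which the characters $\alpha$, $|\alpha|$, $\beta$, $|\beta|$ generate a torsion-free group $X$. All characters are now restricted to $H_1$. Real embeddings are positive there. Distinct embeddings of the same field remain distinct, by Lemma \ref{basic}(4).

For a set $I$ of embeddings of $K$, write $\alpha^I=\prod_{\alpha\in I}\alpha$. Call $I$ \emph{balanced} if $\prod_{\alpha\in I}\alpha(\zeta)=1$ for every $\zeta\in W$. Balanced sets have even cardinality, the converse holds if $w=2$, and a union of complex conjugate pairs is always balanced. Put
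\[
E=\sum_{I\text{ balanced}}\alpha^I\qquad\text{and}\qquad O=\sum_{|I|\text{ odd}}\alpha^I,
\]
and define $E'$ and $O'$ in the same way for $K'$ and $W'$. Expand
\[
\Theta(h)=\sum_{\zeta\in W}|N_{K/\Q}(1-\zeta u_h)| .
\]
If $K$ is totally complex, the norms are positive and $\Theta=wE$. If $K$ has a real place, then $w=2$ and $\Theta=(E+O)+|E-O|$. This is $2E$ or $2O$ according as an even or an odd number of real embeddings exceed $1$ at $h$. The same computation applies to $\Theta'$, with an additional factor $\rho(h)=\prod\max(1,\|q_h\|_{v'})$ from the finite places $v'$. On each chamber $\rho$ agrees with a character that has positive rational values. So each chamber yields an identity between linear combinations of characters,
\begin{equation}\label{identity}
P=\rho P'+c,\qquad P\in\{E,O\},\quad P'\in\{E',O'\},
\end{equation}
where the constant $c$ does not depend on the chamber.

\smallskip\noindent\emph{Step 1: $Q$ consists of units.}
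The sum $P$ contains at least three distinct nontrivial characters. Indeed, $O$ contains the embeddings. If $w=2$, then $E$ contains $\alpha_1\alpha_2$, $\alpha_1\alpha_3$ and $\alpha_2\alpha_3$ for any three embeddings. If $w>2$, then $E$ contains $|\alpha_v|^2$ for every $v$. Since $P'$ has at most $2^{[K':\Q]-1}$ terms, $[K':\Q]\ge3$.

The coefficients of $P'$ are positive. So every term of $\rho P'$ is trivial or occurs in $P$, and its values are algebraic units. Suppose that $P'=E'$. The term $I=\emptyset$ gives $\rho=1$, so $q_h$ is an algebraic integer for $h$ in the chamber. Any nonempty balanced set then shows that $q_h$ is a unit. Suppose that $P'=O'$. For three embeddings, the characters $\rho\beta_1$, $\rho\beta_2$, $\rho\beta_3$ and $\rho\beta_1\beta_2\beta_3$ take unit values, hence so does $\rho^2$. Thus $\rho=1$, and $\beta_1$ takes unit values. In either case $Q$ consists of units. In particular $\rho=1$ on every chamber, and \eqref{walls} holds.

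\smallskip\noindent\emph{Step 2: the case in which $K$ has a real place $v$.}
Every nonconstant pattern of signs of the functionals $\ell_{v'}$, $v'\in S$, occurs on some chamber. Since $|S|\ge3$, we can change the sign of $\ell_v$ alone. So both $E$ and $O$ occur as $P$ in \eqref{identity}. They are different, because $E-O=\prod_\alpha(1-\alpha)$. Subtracting the two identities gives $E-O=\pm(E'-O')$. This says that $|\Fix(u_h)|=|\Fix(q_h)|$ on $H_1\setminus\{1\}$, and Lemma \ref{mobius} applies.

\smallskip\noindent\emph{Step 3: the moduli, when $K$ is totally complex.}
Now $E=P'+c$ and $\sum_v\ell_v=0$. The absolute values of pairwise nonproportional linear functionals are linearly independent. So \eqref{walls} partitions the embeddings of $K'$ into sets $\Sigma_v$, $v\in S$, such that
\[
\log|\beta|=t_\beta\ell_v\ \text{ with }t_\beta\neq0\ \text{ for }\beta\in\Sigma_v,\qquad\sum_{\beta\in\Sigma_v}|t_\beta|=2 .
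\]

Fix $v$, and choose a point of $H\otimes\R$ at which $\ell_v$ vanishes and no other $\ell_{v'}$ does. We count, with multiplicity, the terms of $E$ and of $P'$ whose modulus is largest at this point. That modulus exceeds $1$, so $c$ plays no role. The relevant sets $I$ contain every embedding of modulus greater than $1$ and none of modulus less than $1$. In $E$ there are two of them, since $I$ must contain both or neither of $\alpha_v$ and $\bar\alpha_v$. In $P'$ there are $2^{|\Sigma_v|-1}$ if $w=2$. If $w>2$, then $K'$ is totally complex, $P'=E'$, and there are at least $2^{|\Sigma_v|/2}$. Hence $|\Sigma_v|=2$.

We claim that $t_\beta=\pm1$ for all $\beta$. This is clear if $\Sigma_v$ is a conjugate pair. Otherwise $\Sigma_v$ consists of two real embeddings and $w=2$. Take $\beta\in\Sigma_v$ and $\beta'\in\Sigma_{v'}$ with $v'\ne v$. The character $\beta\beta'$ is a quotient of two terms of $P'$, so $t_\beta\ell_v+t_{\beta'}\ell_{v'}$ lies in the lattice generated by all the $\ell$'s. As $\ell_v$ and $\ell_{v'}$ are part of a basis of this lattice, $t_\beta$ is an integer. The claim follows.

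By the product formula in $K'$, the sum $\sum_{\beta\in\Sigma_v}t_\beta$ does not depend on $v$. If it were $0$, then every $\Sigma_v$ would consist of real embeddings, $w$ would be $2$, and all terms of $E$ would be positive characters. This is impossible, because $\alpha_v\alpha_{v'}$ and $\bar\alpha_v\alpha_{v'}$ are distinct terms of equal modulus. So all the $t_\beta$ are equal. Replacing $q_h$ by $q_h\inv$ if necessary, which does not change $\Theta'$, we may assume that they equal $1$. Two distinct real embeddings cannot have the same modulus. Hence $K'$ is totally complex, $E=E'+c$, and $\Sigma_v=\{\beta_v,\bar\beta_v\}$ with $|\beta_v|=|\alpha_v|$.

\smallskip\noindent\emph{Step 4: the arguments.}
For a set $I$ of embeddings of either field, let $m_I:S\to\{0,1,2\}$ count its members at each place. The modulus of the corresponding term determines $m_I$ up to an additive constant. Fix $v\neq v'$. If $|S|\ge4$, take a third place $v''$, and let $m$ have the values $1,1,2$ at $v,v',v''$ and $0$ elsewhere. No other translate of $m$ takes values in $\{0,1,2\}$. If $|S|=3$, let $m$ be $1$ at $v$ and $v'$ and $0$ at the third place. Its only other admissible translate has odd sum, so it does not come from a balanced set. In both cases $m$ is nonconstant. Comparing the terms of $E$ and $E'$ with the modulus given by $m$, we find that the multiset
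\begin{equation}\label{pairs}
\{\alpha\alpha':\ \alpha\text{ lies at }v,\ \ \alpha'\text{ lies at }v',\ \ \{\alpha,\alpha'\}\text{ is balanced}\}
\end{equation}
equals its analogue for $K'$.

Let $a_v=\alpha_v/|\alpha_v|$ and $b_v=\beta_v/|\beta_v|$. We now write $X$ additively and form squares in the symmetric algebra of $X\otimes\Q$, which is a domain. It suffices to prove that $a_v^2=b_v^2$ for one $v$. For then $a_v=\pm b_v$, so $\alpha_v$ equals $\beta_v$ or $\bar\beta_v$.

If $w=2$, then \eqref{pairs} gives $\{\pm a_v\pm a_{v'}\}=\{\pm b_v\pm b_{v'}\}$ as multisets. Summing squares yields $a_v^2+a_{v'}^2=b_v^2+b_{v'}^2$. These equations for three places imply $a_v^2=b_v^2$.

If $w>2$, then \eqref{pairs} is nonempty exactly when $v$ and $v'$ lie over the same place of the cyclotomic field $\Q(W)$. So $\Q(W)$ and $\Q(W')$ induce the same partition of $S$. Let $B$ be one of its blocks. Choose the $\alpha_v$, $v\in B$, to agree on $W$, and the $\beta_v$ to agree on $W'$. Then \eqref{pairs} gives
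\[
(a_v-a_{v'})^2=(b_v-b_{v'})^2,\qquad v,v'\in B .
\]
The values of $\prod_{v\in B}\alpha_v$ are relative norms, hence units of the cyclotomic field, and a fixed power of any such unit is real and positive. Since $X$ is torsion-free, $\sum_{v\in B}a_v=0$. Likewise $\sum_{v\in B}b_v=0$. Summing the displayed equation over $v'$ therefore gives
\[
|B|\,a_v^2+\sum_{v'\in B}a_{v'}^2=|B|\,b_v^2+\sum_{v'\in B}b_{v'}^2 .
\]
Summing once more, over $v$, shows that the two sums agree. Hence $a_v^2=b_v^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arithmetic}]
If $U$ is torsion-free and the matching is complete, then Lemmas \ref{counts} and \ref{mobius} give $w'=1$ and $\alpha=\beta^{\pm1}$ on $H_1=H$. If $U=\uk$, then Lemma \ref{units} gives $\alpha=\beta^{\pm1}$ on a finite index subgroup $H_1$. In both cases $\alpha(K)=\beta(K')$ by Lemma \ref{basic}(4). So there is an isomorphism $\tau:K'\to K$ with $\tau(q_h)=u_h^{\pm1}$ for $h\in H_1$, the sign being fixed.

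In the first case this gives $\tau(Q)=U$ at once. In the second, $\tau(Q)\subset\uk$. The induced map $\bar Q\to\bar U$ agrees with $h\mapsto h^{\pm1}$ on $H_1$, hence everywhere, so it is onto. Since $w'=w$, we have $\tau(Q)=\uk$.
\end{proof}

\section{Superrigidity and reconstruction}\label{rigidity}

\begin{theorem}\label{main}
Let $(J,U)$ be one of the following pairs in a number field $K$:
\begin{itemize}
\item $J$ is a nonzero ideal of $\ok$ and $U=\uk$, where $K$ is not CM and has unit rank at least $2$; or
\item $(J,U)$ is any Berend pair with $U$ torsion-free.
\end{itemize}
Let $G$ be a discrete group with $C^*_r(G)\cong C^*(J\rtimes U)$. Then
\begin{enumerate}
\item $G$ is isomorphic to a subgroup of $K\rtimes U$ that maps onto $U$, with kernel a $U$-module $M$ commensurable with $J$;
\item there are only finitely many possibilities for $G$ up to isomorphism;
\item if the ring $R=\Z[U]$ is integrally closed, then $G\cong J'\rtimes U$ for a nonzero ideal $J'$ of $R$.
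\end{enumerate}
In particular, $J\rtimes U$ is C*-superrigid if $R$ is a principal ideal domain.
\end{theorem}

\begin{proof}
Part (1) follows from Theorems \ref{structure} and \ref{arithmetic}, since $M$ and $J$ are both commensurable with $\OO_S$.

For (2), note that $R$ spans $K$ by Lemma \ref{basic}(4), and choose $m\ge1$ with $m\OO_S\subset R$. The module $M$ lies between the fractional ideals $m\OO_SM$ and $\OO_SM$. The class group of $\OO_S$ is finite, so there are finitely many such modules up to scaling. For each of them, $H^2(U,M)$ is a finitely generated $R$-module annihilated by every $u-1$ with $u\in U$. It is therefore finite, and there are finitely many extensions.

For (3), let $u_0,\dots,u_r$ generate $U$, and let $I$ be the ideal of the Dedekind domain $R$ generated by the $u_i-1$. Then $IM\subset[G,G]\subset M$. The number of components of the character space of the C*-algebra of an amenable group is the order of the torsion subgroup of its abelianization. Hence
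\[
w\,\bigl[M:[G,G]\bigr]=w\,[J:IJ]=w\,[R:I]=w\,[M:IM],
\]
and $[G,G]=IM$. Choose elements $(b_i,u_i)\in G$. Their commutators are the translations
\[
c_{ij}=(u_i-1)b_j-(u_j-1)b_i\in IM .
\]
Write $1=\sum_i\lambda_i(u_i-1)$ with $\lambda_i\in I\inv$, and put $b=\sum_i\lambda_ib_i$. Then
\[
b_j-(u_j-1)b=\sum_i\lambda_ic_{ij}\in M .
\]
So $G$ contains the transformations $x\mapsto u_jx+(u_j-1)b$, all of which fix $-b$. They generate a complement to $M$, and $G\cong M\rtimes U$. A multiple of $M$ is an ideal of $R$. If $R$ is principal, then $M\cong R\cong J$ as modules.
\end{proof}

\begin{corollary}\label{examples}
The following amenable icc groups are C*-superrigid.
\begin{enumerate}
\item The polycyclic groups $\ok\rtimes\uk$, where $K$ is not CM, has unit rank at least $2$ and class number $1$, and $\ok$ is generated as a ring by its units. An example is $K=\Q(2\cos\frac{2\pi}7)$.
\item The groups $\Z[1/pq]\rtimes\Z^2$, where the generators of $\Z^2$ act by multiplicatively independent integers $p,q\ge2$.
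\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate from Theorem \ref{main}. The example is a totally real cubic field of class number $1$, whose ring of integers is generated by a root of $x^3+x^2-2x-1$.

For (2) we need only check Berend's property. The dual of $\Z[1/pq]$ is the inverse limit of $\R/\Z$ under multiplication by $pq$. A closed invariant set $F$ is the inverse limit of its image $F_0\subset\R/\Z$, and $pF_0=qF_0=F_0$. By Furstenberg's theorem \cite[Theorem IV.1]{F}, such a set $F_0$ is finite or the whole circle. In the first case multiplication by $pq$ permutes $F_0$, so $F$ is finite. In the second, $F$ is the whole solenoid.
\end{proof}

We return to the C*-dynamical system.

\begin{theorem}\label{field}
Let $K$ and $L$ be number fields, and suppose that the systems $(\TT[\ok],\sigma)$ and $(\TT[\ol],\sigma)$ are isomorphic.
\begin{enumerate}
\item If $K$ is not a CM field, or if $[K:\Q]\le6$, then $K\cong L$.
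\item If $K$ is a CM field, then so is $L$, and $K^+\cong L^+$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $G=\ol\rtimes\ul$. By Proposition \ref{corner}, $C^*(G)\cong C^*(\ok\rtimes\uk)$. The character space has dimension equal to the unit rank, so the unit ranks agree. If they are zero, the number of roots of unity is the largest dimension of an irreducible representation. If they are positive, then Lemma \ref{lattices}, together with Lemma \ref{components} for both groups, shows that $(\ok,\uk)$ and $(\ol,\ul)$ have matching orbits, and Lemma \ref{counts} applies. In either case $K$ and $L$ contain the same number of roots of unity.

Under this condition, $\TT[\ok]\cong\TT[\ol]$ implies that $K$ and $L$ have the same Dedekind zeta function \cite{Li}. A field of degree at most $6$ is determined by its zeta function \cite{Pe}. So we may assume that the degree is at least $7$, and then the unit rank is at least $3$.

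Suppose that $K$ is not CM. By Theorem \ref{main}, $G$ is isomorphic to a subgroup of $K\rtimes\uk$ that maps onto $\uk$ with kernel a lattice $M$. In both descriptions of $G$, the translations form the centralizer of $[G,G]$. Hence there is an additive isomorphism $\ol\to M$ that carries the multiplications by $\ul$ onto those by $\uk$. The $\Q$-algebras they generate are isomorphic, so $\Q(\ul)\cong\Q(\uk)=K$. Since $[L:\Q]=\operatorname{rank}M=[K:\Q]$, we obtain $L\cong K$.

Suppose that $K$ is CM. Then $L$ is CM, by (1) with the roles exchanged. In \eqref{walls}, distinct places of either field give nonproportional functionals, and each occurs twice. Hence $|\alpha|=|\beta|^{\pm1}$ for some embeddings. For $h$ in a suitable finite index subgroup, $u_h$ and $q_h$ are totally positive units of $K^+$ and $L^+$, so $\alpha(u_h)=\beta(q_h)^{\pm1}$. These units generate $K^+$ and $L^+$, because a proper subfield of a totally real field has smaller unit rank. Thus $K^+\cong L^+$.
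\end{proof}

\begin{remark}
CM fields cannot be admitted in Theorem \ref{main}. All but finitely many CM extensions $K$ of a given totally real field $F$ satisfy $\uk=\OO_F^*$. For them, the group $\ok\rtimes\uk$ depends only on the $\OO_F$-module $\ok$, for which there are finitely many possibilities. So infinitely many CM fields share the same group. To reconstruct a CM field one would have to use more of the system than Proposition \ref{corner} does. We also do not know whether $C^*(J\rtimes\uk)$ depends on the class of $J$ for the fields in Theorem \ref{main}, nor whether the time evolution can be omitted from Theorem \ref{field}.
\end{remark}

\end{document}
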